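\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\act}{\triangleright}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
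\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Thoma's theorem for compact quantum groups]{Compact quantum groups with algebras of type I.\\ Thoma's theorem in the Kac case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all compact quantum groups of Kac type whose C$^*$-algebra, or von Neumann algebra, is of type I. They are exactly those whose Hopf algebra has a Hopf $*$-subalgebra of finite index obtained from a compact group by a cocycle twist supported on a finite subgroup. This extends Thoma's theorem on discrete groups, and the twist cannot be omitted. The subalgebra is found with the help of intertwiners attached to central elements. We also prove that a rigid C$^*$-tensor category whose simple objects have bounded dimensions is Morita equivalent to an extension of a fusion category by a group.
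\end{abstract}

\maketitle

\section{Introduction}

Thoma's theorem \cite{thoma} says that the C$^*$-algebra of a discrete group is of type I exactly when the group has an abelian subgroup of finite index. The same criterion applies to the group von Neumann algebra \cite{kaniuth}. These are the function algebras of a compact quantum group of Kac type, so one can ask which quantum groups of Kac type have algebras of type I. The Kac condition is essential here: $C(SU_q(2))$ is of type I for $0<q<1$, although it has infinite-dimensional irreducible representations.

Compact groups, finite quantum groups and duals of virtually abelian groups are the obvious examples, and several others are known. The half-liberated group $O_N^*$ has a commutative Hopf subalgebra of index two \cite{bv}. The quantum permutation group $S_4^+$ is a twist of $SO(3)$ along the Klein subgroup \cite{bb}. The quantum groups $A_{p,k,m}(3)$ with $3\nmid k+m$, found by Kula \cite{kula} through the Woronowicz construction \cite{wor88}, have irreducible representations of dimension at most three.

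The problem of extending Thoma's theorem to quantum groups was taken up by Banica and Chirvasitu \cite{bch}. They showed that suitable virtual abelianity conditions give a stationary matrix model, and hence an algebra of type I. In the opposite direction, it is known that a compact quantum group with C$^*$-algebra of type I is coamenable \cite{cks}. To the best of our knowledge, no structure theorem has been available. The literal analogue of Thoma's theorem is false, because the only commutative Hopf subalgebra of $\Pol(S_4^+)$ is $\C$. For a related phenomenon among general Hopf algebras, see \cite{gl}.

The aim of this paper is to solve the problem. Our main result (Theorem \ref{thm_thoma}) says that a twist along a finite subgroup, as for $S_4^+$, is the only correction that Thoma's statement needs. No finite generation is assumed, and the classical theorem is not used.

Part of our argument resembles the method of \cite{kula}. There the invariant tensor defining a quantum group is contracted with its own adjoint. One contraction gives an intertwiner $P$ whose eigenspaces split the fundamental corepresentation. Another gives an intertwiner $Q$ of the tensor square, from which the commutation relations are read off. Our invariant tensor is $\Delta(z)$, where $z$ is central in the von Neumann algebra. Its contraction with its adjoint is a compact intertwiner $P_z$, and the eigenspaces of $P_z$ are finite-dimensional corepresentations stable under the adjoint action. Their tensor products carry intertwiners $\sigma$ which play the role of $Q$. For suitable $z$ these are involutive, and this produces the compact group.

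To select the right central elements we need a second result, which has its own interest (Theorem \ref{thm_cat}). It describes the rigid C$^*$-tensor categories whose simple objects have bounded dimensions. Applied to corepresentations, it also gives a quantum counterpart of Moore's theorem \cite{moore}. Its proof adapts several known ideas. The first step is modelled on the theorem of Schlichting and of Bergman and Lenstra \cite{schlichting,bl}, and on minimal systems of subgroups \cite{gw}. The second uses the rigidity of Q-systems \cite{ik} and the transfer argument for groups with finite conjugacy classes \cite{neumann}, with an averaging familiar from Ocneanu rigidity \cite{eno}. The passage from a symmetric braiding to a twisted group follows \cite{eg}.

\medskip
The paper is organized as follows. Section \ref{sec_general} contains the definitions and the two theorems. The intertwiners $P_z$ are studied in Section \ref{sec_morphisms}, and categories with bounded dimensions in Section \ref{sec_cat}. In Section \ref{sec_comm} we derive the commutation relations and identify the twisted group. The main theorem is proved in Section \ref{sec_proof}, and Section \ref{sec_final} lists some consequences.

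Throughout the paper, scalar products are linear in the second variable, $\Tr$ is the unnormalized trace and $\tr$ the normalized one. We write $\Delta(a)=a_{(1)}\otimes a_{(2)}$.

\section{General theory}
\label{sec_general}

We refer to \cite{nt} for compact quantum groups and C$^*$-tensor categories.

\subsection{Quantum groups}
Let $\G$ be a compact quantum group of Kac type, and let $\HH=\Pol(\G)$ be its Hopf $*$-algebra. The Haar state $h$ is a faithful trace on $\HH$, and the antipode satisfies $S^2=\id$ and $S(a^*)=S(a)^*$. We denote by $C(\G)$ the universal C$^*$-completion of $\HH$, and by $\M=L^\infty(\G)$ the von Neumann algebra generated by $\HH$ on $L^2(\G)$.

A \emph{corepresentation} is a finite-dimensional unitary left $\HH$-comodule. The coefficient spaces $C_V$ of the irreducible corepresentations $V$ are mutually orthogonal and span $\HH$. A \emph{representation} is a unital $*$-representation of $\HH$. The finite-dimensional representations form a rigid C$^*$-tensor category $\Rep\HH$. Its tensor product is defined through $\Delta$, the conjugate of $x$ is $\bar x(a)=x(S(a))^t$, and its dimension function is the usual dimension.

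We use two actions of $\HH$ on itself:
$$b\act a=b_{(1)}aS(b_{(2)}),\qquad b\act' a=b_{(2)}aS(b_{(1)}).$$
Since $h$ is a trace, both extend to representations on $L^2(\G)$. The identity $ba=(b_{(1)}\act a)b_{(2)}$ shows that $a\in\M$ is central if and only if $b\act a=\e(b)a$ for all $b\in\HH$.

Let $K$ be a compact group, $L\subset K$ a finite subgroup, and $\Omega\in\C[L]\otimes\C[L]$ a normalized unitary dual $2$-cocycle. The Hopf $*$-algebra $\Pol(K_\Omega)$ is the coalgebra $\Pol(K)$ with the product
\begin{equation}\label{eq_twist}
a\cdot b=\Omega(a_{(1)},b_{(1)})\,a_{(2)}b_{(2)}\,\Omega^{-1}(a_{(3)},b_{(3)}).
\end{equation}
We call it a \emph{finite twist} of $\Pol(K)$. Equivalently, finite twists are the Hopf $*$-algebras reconstructed by Woronowicz duality from the functors
$$\Rep K\to\Rep L\to\mathrm{Hilb},$$
where the first arrow is restriction and the second is any unitary fiber functor. Indeed, a fiber functor on $\Rep L$ preserves dimensions, so it is given by a cocycle \cite[Section 2]{ny_sun}.

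\begin{defi}
A Hopf $*$-subalgebra $\HH_1\subset\HH$ has \emph{finite index} if $\HH$ is finitely generated as a right $\HH_1$-module. A \emph{stationary model} of $\G$ is a unital $*$-homomorphism $\rho:C(\G)\to M_N(C(X))$, where $X$ is a compact space with a probability measure, such that $h=(\tr\otimes\int_X)\rho$.
\end{defi}

\begin{thm}[Quantum Thoma Theorem]\label{thm_thoma}
For a compact quantum group $\G$ of Kac type the following are equivalent:
\begin{enumerate}
\item $L^\infty(\G)$ is of type I;
\item $C(\G)$ is of type I;
\item the irreducible representations of $C(\G)$ have bounded finite dimensions;
\item $\G$ has a stationary model;
\item $\Pol(\G)$ has a Hopf $*$-subalgebra of finite index which is a finite twist of $\Pol(K)$ for some compact group $K$.
\end{enumerate}
\end{thm}

The proof is completed in Section \ref{sec_proof}. For a group algebra, the subalgebra in (5) is the group algebra of a subgroup of finite index. All irreducible representations of $K$ are then one-dimensional, so this subgroup is abelian and we recover Thoma's theorem.

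\begin{rem}\label{rem_pi}
Condition (3) holds if and only if $\HH$ satisfies a polynomial identity. One direction is the Amitsur--Levitzki theorem. For the other, a multilinear identity of $\HH$ passes to the von Neumann algebra generated by any representation. In particular, if the irreducible representations have dimension at most $n$, then $\M$ is a direct sum of algebras $M_k\otimes Z_k$ with $k\le n$ and $Z_k$ commutative.
\end{rem}

\subsection{Tensor categories}
By a \emph{category} we mean an essentially small rigid C$^*$-tensor category with simple unit, closed under sums and subobjects. It is a \emph{fusion category} if it has finitely many classes of simple objects. We write $d$ for the dimension, $XY$ for $X\otimes Y$, and $X\subset Y$ if $X$ is isomorphic to a subobject of $Y$.

We need two standard facts on Morita equivalence.
\begin{itemize}
\item[(M1)] Let $\cM$ be a semisimple left module C$^*$-category over $\cC$, generated by a simple object $m$. Suppose that $\Mor(Xm,m)=0$ for all but finitely many simple $X$. Then $\cM$ is the category of right modules over a connected Q-system $A\in\cC$, and $m$ corresponds to $A$ \cite{ostrik,ny_morita}.
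\item[(M2)] For a connected Q-system $A$, the $A$-bimodules form a category $\cD$, said to be \emph{Morita equivalent} to $\cC$. Together with the left and right $A$-modules, $\cC$ and $\cD$ form a rigid C$^*$-$2$-category in which $A=m\bar m$. Moreover, $\cC$ is equivalent to the category of bimodules over the connected Q-system $B=\bar mm\in\cD$ \cite{muger_morita,ny_morita}.
\end{itemize}

\begin{thm}[Bounded dimensions]\label{thm_cat}
The simple objects of a category $\cC$ have bounded dimensions if and only if $\cC$ is Morita equivalent to a category $\cD=\bigoplus_{g\in\Gamma}\cD_g$, faithfully graded by a group $\Gamma$, with $\cD_e$ a fusion category.
\end{thm}

\section{Morphisms attached to central elements}
\label{sec_morphisms}

In this section $\G$ is any compact quantum group of Kac type. If $z\in Z(\M)$, then $\Delta(z)$ commutes with $\Delta(\HH)$. Writing this as
$$b_{(2)}z_{(1)}\otimes b_{(3)}z_{(2)}=z_{(1)}b_{(2)}\otimes z_{(2)}b_{(3)},$$
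and multiplying by $S(b_{(1)})\otimes1$ on the left and by $1\otimes S(b_{(4)})$ on the right, we obtain
\begin{equation}\label{eq_invariance}
z_{(1)}\otimes b\act z_{(2)}=S(b_{(1)})z_{(1)}b_{(2)}\otimes z_{(2)},\qquad b\in\HH.
\end{equation}
This is the invariance property of the tensor $\Delta(z)$. For $z\in Z(\HH)$ we put
$$W(z)=\{(f\otimes\id)\Delta(z): f\in\HH^*\}.$$

\begin{lemma}\label{lem_W}
Let $z\in Z(\HH)$. Then $W(z)$ is the smallest left coideal containing $z$. It is finite-dimensional and stable under $\act$. For every trace $\tau$ on $\HH$, the elements $(\tau\otimes\id)\Delta(z)$ and $(\id\otimes\tau)\Delta(z)$ are central.
\end{lemma}

\begin{proof}
The first assertion holds in any coalgebra, and stability follows from \eqref{eq_invariance}. Next, $\tau(S(b_{(1)})ab_{(2)})=\tau(ab_{(2)}S(b_{(1)}))=\e(b)\tau(a)$. So \eqref{eq_invariance} shows that $(\tau\otimes\id)\Delta(z)$ is $\act$-invariant, hence central. For the other element, use the opposite comultiplication.
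\end{proof}

For a group algebra, the next theorem is the familiar fact that the center is spanned by finite conjugacy classes.

\begin{thm}\label{thm_center}
The space $Z(\HH)$ is dense in $Z(\M)$ for the norm of $L^2(\G)$.
\end{thm}

\begin{proof}
Fix $z\in Z(\M)$ and regard $\Delta(z)\in L^2(\G)\otimes L^2(\G)$ as a Hilbert--Schmidt operator on $L^2(\G)$:
$$T_z(a)=(h\otimes\id)\big((a\otimes1)\Delta(z)\big).$$
By \eqref{eq_invariance} and the trace property, $b\act T_z(a)=T_z(b\act' a)$. Both actions are $*$-representations. Hence the contraction of the tensor with its adjoint,
$$P_z=T_zT_z^*,$$
is a positive compact operator commuting with $\act$.

Write $z=\sum_Vz_V$ with $z_V\in C_V$. Since $\Delta(z_V)\in C_V\otimes C_V$, the operator $T_z$ maps $C_{\bar V}$ into $C_V$. Thus $P_z$ commutes with the projections onto the spaces $C_V$. An eigenspace of $P_z$ for a nonzero eigenvalue is finite-dimensional and is the sum of its intersections with the $C_V$. It is therefore contained in $\HH$.

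We have $z_V=(\e\otimes\id)\Delta(z_V)\in T_z(C_{\bar V})$, so $z$ lies in the closure of the range of $P_z$. Hence $z$ is the sum of its projections onto the eigenspaces just described. Each projection belongs to $\HH$ and is $\act$-invariant, so it belongs to $Z(\HH)$.
\end{proof}

\section{Categories with bounded dimensions}
\label{sec_cat}

For a category $\cD$, let $\Sigma(\cD)$ be the set of classes of simple objects occurring in $Y\bar Y$ for some simple $Y$. It is closed under conjugates. We denote by $\cD_{\rm ad}$ the subcategory it generates.

\subsection{Choice of a module category}

\begin{prop}\label{prop_sigma}
If the simple objects of $\cC$ have bounded dimensions, then $\cC$ is Morita equivalent to a category $\cD$ with $\Sigma(\cD)$ finite.
\end{prop}

\begin{proof}
For a simple object $n$ of a semisimple left module C$^*$-category $\cM$, put
$$\ell(n)=\sum_{X\in\Irr\cC}\dim\Mor(Xn,n),\qquad \supp n=\{X\in\Irr\cC:\Mor(Xn,n)\neq0\},$$
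and let $\ell(\cM)=\sup_n\ell(n)$. For $\cM=\cC$ we have $\ell(Y)\le d(Y)^2$, so $\ell(\cC)$ is finite. Choose a nonzero $\cM$ for which the positive integer $\ell=\ell(\cM)$ is as small as possible. For a nonempty finite set $\Phi\subset\Irr\cC$, let $Y_\Phi$ be the direct sum of its elements. Call a simple object $n$ \emph{$\Phi$-full} if $\ell(n)=\ell$ and $\supp n\subset\Phi$.

\medskip\noindent{\bf Step 1.}
We claim that, for some $\Phi$, the object $Y_\Phi n$ has a $\Phi$-full summand for every simple $n$.

Otherwise, choose for each $\Phi$ a simple $n_\Phi$ for which this fails. Take an ultrafilter $\omega$ on the set of all $\Phi$ which contains every tail $\{\Phi:\Phi\supset\Phi_0\}$, and form the ultrapower $\cM^\omega$. Its objects are the families in $\cM$ of bounded length. Its morphisms are the bounded families of morphisms, modulo those tending to zero in norm along $\omega$. The dimension of a morphism space is the $\omega$-limit of the dimensions, and projections lift. So $\cM^\omega$ is a semisimple C$^*$-category. The category $\cC$ acts on it termwise, because for simple $n$ the number $\dim\End(Xn)=\dim\Mor(\bar XXn,n)$ is at most $\ell$ times the length of $\bar XX$.

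Let $\cM'$ be the module subcategory generated by $(n_\Phi)$. A simple object $n'$ of $\cM'$ is represented by simple summands $n'_\Phi\subset Xn_\Phi$, for a fixed simple $X$. Each finite partial sum of $\ell(n')$ equals the corresponding sum for $n'_\Phi$ for $\omega$-almost all $\Phi$. Hence $\ell(n')\le\ell$. If $\ell(n')=\ell$, then $n'_\Phi$ is $(\supp n')$-full for $\omega$-almost all $\Phi$. As $\omega$-almost all $\Phi$ contain $X$ and $\supp n'$, this contradicts the choice of $n_\Phi$. So $\ell(\cM')<\ell$, contrary to minimality. The claim follows.

\medskip\noindent{\bf Step 2.}
Fix such a $\Phi$ and put $Y=Y_\Phi$. Every simple $n$ satisfies $n\subset\bar Yn'$ for some $\Phi$-full $n'$. If $X\in\supp n$, then $\Mor(YX\bar Yn',n')\ne0$. So $YX\bar Y$ contains an element of $\Phi$, and $X\subset\bar YYY$. Thus all supports lie in one finite set $\Phi_1$.

Replace $\cM$ by the subcategory generated by a simple object $m$, and let $A=m\bar m$ and $\cD$ be as in (M1) and (M2). The support of a simple $n\in\cM$ is the set of constituents of $n\bar n$. Let $Z\in\cD$ be simple, and decompose $mZ=\bigoplus_i n_i$ into simple objects. Since $Z\subset\bar mn_j$, we have $n_i\subset An_j$ for all $i,j$. So the constituents of
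$$mZ\bar Z\bar m=\bigoplus_{i,j}n_i\bar n_j$$
lie in the finite set $\Phi_2$ of constituents of $AY_{\Phi_1}$. If $P\subset Z\bar Z$ is simple, then $mP\bar m$ contains some $X\in\Phi_2$, so $P\subset\bar mXm$. Hence $\Sigma(\cD)$ is finite.
\end{proof}

\subsection{The adjoint subcategory}
In this subsection we assume that $\Sigma=\Sigma(\cD)$ is finite, and we write $\cE=\cD_{\rm ad}$.

\begin{lemma}\label{lem_orbits}
The group of classes of invertible objects of $\cD$, acting by right multiplication, has finitely many orbits on $\Irr\cD$.
\end{lemma}

\begin{proof}
The multiplicity of a simple $P$ in $Y\bar Y$ is $\dim\Mor(Y,PY)\le d(P)$. So the algebras $Y\bar Y$, for $Y$ simple, have only finitely many underlying objects.

On a given object $A$ there are finitely many separable algebra structures up to isomorphism (cf.\ \cite{ik}). We recall the reason. The associative multiplications form an affine scheme on which $\operatorname{Aut}(A)$ acts. Its tangent space at a point consists of the Hochschild $2$-cocycles, and the tangent space to the orbit consists of the coboundaries. For a separable algebra the bimodule category is semisimple, so these spaces coincide and the orbit is open. A Noetherian space contains only finitely many disjoint nonempty open sets.

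The algebras $Y\bar Y$ are separable, so they fall into finitely many isomorphism classes. The functor $X\mapsto X\bar Y$ is an equivalence of left $\cD$-module categories from $\cD$ to the right $Y\bar Y$-modules, and it sends $Y$ to the regular module \cite{ostrik}. An algebra isomorphism $Y\bar Y\cong Y'\bar Y'$ therefore gives a module autoequivalence of $\cD$ sending $Y$ to $Y'$. Every such autoequivalence is right multiplication by an invertible object.
\end{proof}

\begin{lemma}\label{lem_lattice}
There is a free abelian group $\Lambda_0$ of finite rank, consisting of classes of invertible objects of $\cE$, such that $gY\cong Yg$ for all $g\in\Lambda_0$ and $Y\in\Irr\cE$. It acts freely on $\Irr\cE$, with finitely many orbits.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of classes of invertible objects of $\cE$. If $Y,Y'\in\Irr\cE$ and $Y'\cong Yg$, then $g\subset\bar YY'$ lies in $\cE$. By Lemma \ref{lem_orbits}, $\Irr\cE$ is a disjoint union of orbits $Y_1\Lambda,\dots,Y_r\Lambda$, and we take $Y_1=1$.

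Only finitely many $g\in\Lambda$ satisfy $Y_jg\subset PY_i$ for some $i,j$ and some $P\in\Sigma$. Let $\Lambda'$ be the subgroup they generate. By induction on the number of factors, every constituent of a product of elements of $\Sigma$ lies in $\bigcup_iY_i\Lambda'$. So $\Lambda=\Lambda'$ is finitely generated.

Conjugation by $\Lambda$ permutes $\Sigma$, because $gY\bar Y\bar g=(gY)\overline{(gY)}$. Hence it permutes the finitely many constituents of products of $k$ elements of $\Sigma$, for each $k$. So all its orbits on $\Irr\cE$ are finite. The elements of $\Lambda$ which commute with $Y_1,\dots,Y_r$ and with a finite generating set of $\Lambda$ thus form a central subgroup of finite index. This subgroup is finitely generated and commutes with all of $\Irr\cE$. Let $\Lambda_0$ be a torsion-free subgroup of finite index in it. The stabilizer of $Y$ consists of constituents of $\bar YY$, so it is finite, hence trivial.
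\end{proof}

\begin{prop}\label{prop_adjoint}
If $\Sigma(\cD)$ is finite, then $\cD_{\rm ad}$ is a fusion category.
\end{prop}

\begin{proof}
Suppose not. Then $\Lambda_0$ is nontrivial and has a nonzero homomorphism $\varphi:\Lambda_0\to\R$. We shall extend $\varphi$ to a grading of $\cE$.

Let $T$ be a finite set of representatives of the $\Lambda_0$-orbits, and define $f^0(Yg)=\varphi(g)$ for $Y\in T$ and $g\in\Lambda_0$. We identify functions on $\Irr\cE$ with natural endomorphisms of the identity functor. Put
$$c_{X,U}=f^0_{XU}-1_X\otimes f^0_U\in\End(XU).$$
This family is natural in both variables, and
\begin{equation}\label{eq_cocycle}
c_{X,Ug}=c_{X,U}\otimes1_g\quad(g\in\Lambda_0),\qquad c_{XX',U}=c_{X,X'U}+1_X\otimes c_{X',U}.
\end{equation}
Let $\Tr_Y$ be the right partial categorical trace, let $\kappa=\sum_{Y\in T}d(Y)^2$, and set
$$f_X=\kappa^{-1}\sum_{Y\in T}d(Y)\Tr_Y(c_{X,Y}).$$
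This is a natural self-adjoint endomorphism, so it is given by a real function $f$ on $\Irr\cE$. For $g\in\Lambda_0$ and simple $Y$ we have $gY\cong Yg$, so $c_{g,Y}=\varphi(g)$. Hence $f(g)=\varphi(g)$.

We claim that
\begin{equation}\label{eq_slide}
\sum_{Y\in T}d(Y)\Tr_Y(c_{X,X'Y})=\sum_{U\in T}d(U)\Tr_U(c_{X,U})\otimes1_{X'}.
\end{equation}
For simple $Y$ and $U$, let $v$ run through a maximal family of isometries $U\to X'Y$ with orthogonal ranges, and put
$$t(Y,U)=d(Y)\sum_v\Tr_Y\big((1_X\otimes v)\,c_{X,U}\,(1_X\otimes v^*)\big).$$
The left side of \eqref{eq_slide} is $\sum_{Y\in T}\sum_Ut(Y,U)$. By \eqref{eq_cocycle} we have $t(Yg,Ug)=t(Y,U)$, so it also equals $\sum_{U\in T}\sum_Yt(Y,U)$. Fix $U$. Let $R:1\to\bar X'X'$ and $\bar R:1\to X'\bar X'$ be a standard solution of the conjugate equations, and put
$$\tilde v=(1_{\bar X'}\otimes v^*)(R\otimes1_Y):Y\to\bar X'U.$$
By Frobenius reciprocity, the morphisms $(d(Y)/d(U))^{1/2}\tilde v$ are isometries whose ranges decompose $\bar X'U$. Thus $\sum_{Y,v}d(Y)\tilde v\tilde v^*=d(U)1_{\bar X'U}$. Substituting $v^*=(\bar R^*\otimes1_U)(1_{X'}\otimes\tilde v)$ and using the trace property, we get
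$$\sum_Yt(Y,U)=d(U)\Tr_{\bar X'U}\big((1_X\otimes\bar R\otimes1_U)\,c_{X,U}\,(1_X\otimes\bar R^*\otimes1_U)\big).$$
Since $\Tr_{\bar X'}(\bar R\bar R^*)=1_{X'}$, this equals $d(U)\Tr_U(c_{X,U})\otimes1_{X'}$. So \eqref{eq_slide} holds.

By \eqref{eq_cocycle} and \eqref{eq_slide}, $f_{XX'}=f_X\otimes1+1\otimes f_{X'}$. In other words, $f(Z)=f(X)+f(X')$ for simple objects with $Z\subset XX'$.

Now let $P\in\Sigma$, say $P\subset Y\bar Y$ with $Y\in\Irr\cD$. Then $Y\subset PY$, so $Y\subset P^{\otimes k}Y$ for every $k\ge1$. Hence $P^{\otimes k}$ and $Y\bar Y$ have a common constituent, and $kf(P)$ lies in the finite set $f(\Sigma)$ for every $k$. So $f$ vanishes on $\Sigma$, and therefore on all of $\Irr\cE$. This contradicts $f|_{\Lambda_0}=\varphi\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cat}]
Every category $\cD$ has a faithful grading by a group with $\cD_e=\cD_{\rm ad}$, the universal grading of \cite{gn}. Its construction does not require finite rank: two simple objects $X,Y$ have the same degree when $X\subset PY$ for some $P\in\cD_{\rm ad}$. So one implication follows from Propositions \ref{prop_sigma} and \ref{prop_adjoint}.

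Conversely, if $\cD_e$ is a fusion category and $Y\in\cD$ is simple, then $Y\bar Y\in\cD_e$ and $d(Y)^2\le\sum_{P\in\Irr\cD_e}d(P)^2$. Every simple object of $\cC$ is contained in $mY\bar m$ for some simple $Y$, so its dimension is bounded too.
\end{proof}

\subsection{Factorization of invariant endomorphisms}
We shall use Theorem \ref{thm_cat} in the following form.

\begin{prop}\label{prop_factor}
Suppose that the simple objects of $\cC$ have bounded dimensions. Then there are a full fusion subcategory $\cL\subset\cC$ and an object $\pi_0\in\cL$ with the following property. Let $\zeta$ be a natural endomorphism of the identity functor of $\cC$ such that $\zeta_{\pi x\pi'}=1_\pi\otimes\zeta_x\otimes1_{\pi'}$ for all $x\in\cC$ and $\pi,\pi'\in\cL$. Then, for all $x,y\in\cC$, the morphism $\zeta_{yx}$ is a finite linear combination of morphisms
$$(\alpha\otimes1_x)(1_y\otimes\beta),\qquad\alpha\in\Mor(y\pi_0,y),\quad\beta\in\Mor(x,\pi_0x).$$
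\end{prop}

\begin{proof}
Let $\cD$ and $\Gamma$ be as in Theorem \ref{thm_cat}, and identify $\cC$ with the bimodules over $B=\bar mm\in\cD$. In this proof $\otimes$ is the product of $\cD$ and $\otimes_B$ is that of $\cC$. Each $\cD_g$ has finitely many simple objects, since they all occur in products $P\otimes Y$ with $P\in\Irr\cD_e$ and a fixed simple $Y\in\cD_g$.

Let $\Gamma_0$ be the finite set of degrees occurring in $B$. A simple $P$ occurs in $B$ if and only if $m\subset mP$. If $P$ and $P'$ both occur, then $m\subset mPP'$, so some constituent of $P\otimes P'$ occurs as well. Thus $\Gamma_0$ is a subgroup. Let $\cL$ consist of the bimodules all of whose degrees lie in $\Gamma_0$. A simple bimodule is a summand of $B\otimes P\otimes B$ for any of its constituents $P$ in $\cD$, so $\cL$ is a fusion subcategory. Put $\pi_0=B\otimes B$.

The degrees of a simple bimodule lie in a single double coset of $\Gamma_0$. Suppose that simple bimodules $x,x'$ have the same double coset, and choose simple constituents $Y\subset x$ and $Y'\subset x'$ in $\cD$. Then $Y'\subset P\otimes Y\otimes P'$ for some simple $P,P'$ with degrees in $\Gamma_0$. Hence
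$$x'\subset(B\otimes P\otimes B)\otimes_Bx\otimes_B(B\otimes P'\otimes B),$$
and $\zeta$ takes the same value on $x$ and $x'$. So $\zeta$ comes from a $\Gamma_0$-bi-invariant function on $\Gamma$, again denoted by $\zeta$, which acts on all objects of $\cD$ through the degree.

Let $\mu:B\otimes B\to B$ be the multiplication, and let $\nu$ be a bimodule section of $\mu$. They induce morphisms $p:y\otimes x\to y\otimes_Bx$ and $\iota:y\otimes_Bx\to y\otimes x$ in $\cD$, with $p\iota=1$. For a coset $I=\Gamma_0g$, let $t_I$ be the projection of $y$ onto the degrees in $I$. It is a left $B$-module map. For $J=g'\Gamma_0$, let $s_J$ be the analogous projection of $x$, a right $B$-module map. The value $\zeta(gg')$ depends only on $I$ and $J$, and we denote it by $\zeta(IJ)$. By naturality in $\cD$,
$$\zeta_{y\otimes_Bx}=p\,\zeta_{y\otimes x}\,\iota=\sum_{I,J}\zeta(IJ)\,p(t_I\otimes s_J)\iota,$$
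and the sum is finite. Define bimodule maps
\begin{align*}
\beta_J&=(1_B\otimes s_J)(\nu\otimes_B1_x):x\to B\otimes x=\pi_0\otimes_Bx,\\
\alpha_I&=(1_y\otimes_B\mu)(t_I\otimes1_B):y\otimes_B\pi_0=y\otimes B\to y.
\end{align*}
Then $1_y\otimes_B\beta_J=(1_y\otimes s_J)\iota$ and $\alpha_I\otimes_B1_x=p(t_I\otimes1_x)$. This gives the required form.
\end{proof}

\section{Commutation relations}
\label{sec_comm}

In this section we assume that all irreducible representations of $\HH$ have dimension at most $n$. They separate the points of $\HH$, since $\HH\subset C(\G)$. We apply Proposition \ref{prop_factor} to $\cC=\Rep\HH$. The fusion subcategory $\cL$ defines a finite-dimensional quotient Hopf $*$-algebra
$$q:\HH\to\F=\bigoplus_{\pi\in\Irr\cL}\End(H_\pi).$$
The central elements that we select are those in the $*$-subalgebra
$$Z_0=\{z\in Z(\HH):(q\otimes\id)\Delta(z)=1\otimes z,\ (\id\otimes q)\Delta(z)=z\otimes1\}.$$

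\begin{lemma}\label{lem_factor}
For $z\in Z_0$, the action $\act$ of $\HH$ on $W(z)$ factors through $q$.
\end{lemma}

\begin{proof}
The natural endomorphism $\zeta_x=x(z)$ satisfies the hypothesis of Proposition \ref{prop_factor}. Fix an irreducible representation $x$. Let $\HH$ act on $\End(H_x)$ by $b\cdot T=x(b_{(1)})Tx(S(b_{(2)}))$, so that $x:W(z)\to\End(H_x)$ is a module map.

Since irreducible representations separate points, $x(W(z))$ is spanned by the first-leg slices of the operators $(y\otimes x)\Delta(z)=\zeta_{yx}$, with $y$ irreducible. By Proposition \ref{prop_factor}, these slices lie in the span of the operators $(\phi\otimes1)\beta$, where $\phi\in H_{\pi_0}^*$ and $\beta\in\Mor(x,\pi_0x)$. For fixed $\beta$, the map $\phi\mapsto(\phi\otimes1)\beta$ is a module map from $\bar\pi_0$ to $\End(H_x)$. As $\bar\pi_0\in\cL$, the ideal $\ker q$ annihilates $x(W(z))$. This holds for every $x$, so $\ker q$ annihilates $W(z)$.
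\end{proof}

With the action $\act$ and the coaction $\Delta$, each $W(z)$ is a Yetter--Drinfeld module, that is,
$$\Delta(b\act w)=b_{(1)}w_{(1)}S(b_{(3)})\otimes b_{(2)}\act w_{(2)}.$$
Both structures are unitary for the scalar product of $L^2(\G)$. Let $\mathcal S$ be the class of finite direct sums of tensor products of the modules $W(z)$, $z\in Z_0$. On each of them the action factors through $q$. Write the coaction as $w\mapsto w_{(-1)}\otimes w_{(0)}$. The braiding of Yetter--Drinfeld modules gives intertwiners of corepresentations
\begin{equation}\label{eq_sigma}
\sigma_{W,W'}:W\otimes W'\to W'\otimes W,\qquad w\otimes w'\mapsto(w_{(-1)}\act w')\otimes w_{(0)}.
\end{equation}
They are unitary, being the flip composed with the image of a unitary matrix under a $*$-representation. For $w\in W(z)$ and $w'\in W(z')$ they encode the commutation relation $ww'=(w_{(1)}\act w')w_{(2)}$ in $\HH$.

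\begin{lemma}\label{lem_symmetric}
For all $W,W'\in\mathcal S$ we have $\sigma_{W',W}\sigma_{W,W'}=1$ and $(\id\otimes\Tr)\sigma_{W,W}=1$.
\end{lemma}

\begin{proof}
By the hexagon identities, it suffices to prove the first formula for $W=W(z)$ with $z\in Z_0$. The action on $W'$ factors through $q$, and $(q\otimes\id)\Delta(z)=1\otimes z$. So $\sigma_{W,W'}(z\otimes w')=w'\otimes z$. Since $z$ is central, we also have $\sigma_{W',W}(w'\otimes z)=z\otimes w'$.

Thus the intertwiner $T=\sigma_{W',W}\sigma_{W,W'}-1$ vanishes on $z\otimes W'$. The space $\{w\in W:T(w\otimes W')=0\}$ is the kernel of the intertwiner $W\to W\otimes W'\otimes\overline{W'}$ which corresponds to $T$ by Frobenius reciprocity. It is a subcomodule containing $z$, so it equals $W$ by Lemma \ref{lem_W}.

The operator $\theta_W=(\id\otimes\Tr)\sigma_{W,W}$ is an intertwiner of corepresentations, given by $w\mapsto w_{(-1)}\act w_{(0)}$. For $W=W(z)$ it fixes $z$, by Lemma \ref{lem_factor} and the definition of $Z_0$. Hence it is the identity. As the braiding is symmetric, $\theta$ is multiplicative on tensor products, and the second formula follows.
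\end{proof}

Let $\cR$ be the full category of corepresentations which are isomorphic to subcomodules of objects of $\mathcal S$. It is closed under conjugates, because $W(z)^*=W(z^*)$ in $\HH$. So the coefficients of its objects span a Hopf $*$-subalgebra $\HH_1\subset\HH$. Note that $Z_0\subset\HH_1$.

\begin{thm}\label{thm_twist}
The Hopf $*$-algebra $\HH_1$ is a finite twist of $\Pol(K)$ for some compact group $K$.
\end{thm}

\begin{proof}
Put $\F_1=q(\HH_1)$, and let $\cR_1$ be its fusion category of corepresentations. Composing coactions with $q$ gives a unitary tensor functor $\cR\to\cR_1$. Every object of $\cR_1$ embeds in the image of an object of $\mathcal S$.

Formula \eqref{eq_sigma} uses only the $\F_1$-comodule structure of $W$. So $\sigma_{W,W'}$ is natural in $W$ with respect to all $\F_1$-comodule maps. By Lemma \ref{lem_symmetric} we have $\sigma_{W,W'}=\sigma_{W',W}^{-1}$, so the same holds in $W'$. Hence $\sigma$ passes to subcomodules and defines unitary symmetric braidings on $\cR_1$ and on $\cR$. The functor $\cR\to\cR_1$ preserves them.

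By Lemma \ref{lem_symmetric}, the twist $\theta$ of $\cR_1$ is trivial. The Doplicher--Roberts theorem \cite{dr,muger_dr} says that a symmetric category with trivial twist is unitarily and symmetrically equivalent to the representation category of a compact group. So $\cR_1\simeq\Rep L$, and $L$ is finite.

Composing $\cR\to\Rep L$ with the forgetful functor of $L$ gives a symmetric unitary fiber functor on $\cR$. By Tannaka duality, $\cR\simeq\Rep K$ for a compact group $K$, and $\cR\to\Rep L$ is restriction along a homomorphism $L\to K$. This homomorphism is injective, since every representation of $L$ embeds in a restricted one.

The canonical fiber functor of $\HH_1$ is the composition of $\cR\to\cR_1$ with that of $\F_1$. It therefore has the form $\Rep K\to\Rep L\to\mathrm{Hilb}$, as required.
\end{proof}

\section{Proof of the main theorem}
\label{sec_proof}

\subsection{From type I to bounded dimensions}

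\begin{prop}\label{prop_bounded}
If $\M$ is of type I, then the irreducible representations of $\HH$ have bounded finite dimensions.
\end{prop}

\begin{proof}
The algebra $\M$ is finite, so $\M=\prod_{k\ge1}M_k\otimes Z_k$ with $Z_k$ commutative. Choose $k_0$ such that the central projection $p$ onto the summands with $k\le k_0$ satisfies $h(p)>1/2$.

Let $x$ be a finite-dimensional irreducible representation of $\HH$. The map $\delta_x=(x\otimes\id)\Delta$ satisfies $(\tr\otimes h)\delta_x=h$. So it extends to a trace-preserving normal $*$-homomorphism $\M\to\End(H_x)\otimes\M$. The projections $\delta_x(p)$ and $1\otimes p$ commute and both have trace greater than $1/2$. Hence their product is nonzero.

There is thus an irreducible representation $y$ of the C$^*$-algebra $\M$ with $y(p)=1$ and $(\id\otimes y)\delta_x(p)\neq0$. Then $(\id\otimes y)\delta_x$ contains an irreducible representation $y'$ of $\M$ with $y'(p)=1$. Both $y$ and $y'$ have dimension at most $k_0$. On $\HH$ we have $y'\subset x\otimes y$. By Frobenius reciprocity $x\subset y'\otimes\bar y$, so $\dim x\le k_0^2$.

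The finite-dimensional representations of $\M$ separate its points. Restricting them to $\HH$ and decomposing, we embed $\HH$ in a product of matrix algebras of size at most $k_0^2$. Remark \ref{rem_pi} ends the proof.
\end{proof}

\subsection{Finiteness of the index}
We return to the assumptions and notation of Section \ref{sec_comm}. Call two irreducible corepresentations $V,V'$ \emph{equivalent modulo $\cR$} if $V'\subset V\otimes U$ for some $U\in\cR$. This is an equivalence relation. It holds if and only if $\bar V\otimes V'$ has a constituent in $\cR$.

\begin{prop}\label{prop_index}
There are at most $n(\dim\F)^2$ classes modulo $\cR$. In particular, $\HH_1$ has finite index in $\HH$.
\end{prop}

\begin{proof}
We first prove an inequality of Pimsner--Popa type \cite{pp}. The Haar state of $\F$, composed with $q$, is the idempotent tracial state
$$\psi=\sum_{\pi\in\Irr\cL}\frac{(\dim\pi)^2}{\dim\F}\,\tr\circ\pi.$$
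Put $E_\F(a)=\psi(a_{(1)})a_{(2)}\psi(a_{(3)})$. This is a convex combination of the maps $a\mapsto\tr\pi(a_{(1)})\,a_{(2)}\tr\pi'(a_{(3)})$. As in the preceding proof, these extend to $h$-preserving normal unital completely positive maps on $\M$. The identity map occurs among them with weight $(\dim\F)^{-2}$. So $E_\F(a)\ge(\dim\F)^{-2}a$ for positive $a\in\M$. On $L^2(\G)$ the map $E_\F$ is an idempotent contraction, hence an orthogonal projection. By Lemma \ref{lem_W}, $E_\F(Z(\HH))=Z_0$.

Let $E_Z$ be the center-valued trace of $\M$. By Remark \ref{rem_pi}, $E_Z(a)\ge a/n$ for $a\ge0$. By Theorem \ref{thm_center}, $E_Z$ is the orthogonal projection onto the closure of $Z(\HH)$ in $L^2(\G)$. This closure is invariant under $E_\F$. Therefore $E_0=E_\F E_Z$ is the orthogonal projection onto the closure of $Z_0$.

Let $E_1$ be the trace-preserving conditional expectation of $\M$ onto $\HH_1''$. Since $Z_0\subset\HH_1$, we have $E_0=E_0E_1$. Hence, in the operator norm of $\M$,
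\begin{equation}\label{eq_pp}
\|E_1(a)\|\ge\|E_0(a)\|\ge\frac{\|a\|}{n(\dim\F)^2}\qquad(a\ge0).
\end{equation}

Next, the counit is contractive for this norm. Indeed, take a finite-dimensional representation $y$ of $\M$, and let $\bar y$ be the conjugate of its restriction to $\HH$. Then $(\id\otimes y)\delta_{\bar y}$ is a representation of $\M$. Its restriction to $\HH$ is $\bar y\otimes y$, which contains $\e$.

Let $V_1,\dots,V_r$ be pairwise inequivalent modulo $\cR$, with characters $\chi_1,\dots,\chi_r$. Put $b=\sum_i\chi_i/\dim V_i$ and $a=b^*b$. For $i\ne j$ no constituent of $\bar V_i\otimes V_j$ lies in $\cR$, so $E_1(\chi_i^*\chi_j)=0$. As $\|\chi_i\|\le\dim V_i$, we get $\|E_1(a)\|\le r$. On the other hand, $\|a\|\ge\e(a)=r^2$. Now \eqref{eq_pp} gives $r\le n(\dim\F)^2$.

Finally, if the $V_i$ represent all the classes, then $\HH=\sum_iC_{V_i}\HH_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_thoma}}
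The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are standard, and (1)$\Rightarrow$(3) is Proposition \ref{prop_bounded}. The implication (3)$\Rightarrow$(5) follows from Theorem \ref{thm_twist} and Proposition \ref{prop_index}.

Assume (5), with $\HH_1=\Pol(K_\Omega)$ and $\Omega\in\C[L]\otimes\C[L]$. The twisted product \eqref{eq_twist} involves only left and right translations by $L$. So, for each $k\in K$, the functions vanishing on $LkL$ form an ideal of $\HH_1$ of codimension at most $|L|^2$. These ideals have zero intersection. Hence $\HH_1$ embeds in a product of matrix algebras of bounded size, and so does $M_r(\HH_1)$ for each $r$. If $\HH$ is generated by $r$ elements as a right $\HH_1$-module, left multiplication embeds $\HH$ in $\End_{\HH_1}(\HH)$. The latter is a quotient of a subalgebra of $M_r(\HH_1)$. Thus $\HH$ satisfies a polynomial identity, and (3) holds by Remark \ref{rem_pi}.

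Assume (3), with bound $n$. Then $\M=\bigoplus_{k\le n}M_k\otimes Z_k$ embeds, preserving the trace, in $M_{n!}\otimes\bigoplus_kZ_k$. This gives (4). Conversely, a stationary model is injective on $\HH$, because $h$ is faithful there. So (4) implies that $\HH$ satisfies a polynomial identity, which gives (3). \qed

\section{Final remarks and open problems}
\label{sec_final}

The twist in Theorem \ref{thm_thoma} cannot be removed by passing to a smaller subalgebra of finite index. The algebra $\Pol(S_4^+)$ is a noncommutative finite twist of $\Pol(SO(3))$ \cite{bb}. Every nontrivial irreducible representation of $SO(3)$ generates its representation category. So $\Pol(S_4^+)$ has no Hopf subalgebras other than $\C$ and itself.

For matrix quantum groups the theorem has ring-theoretic consequences.

\begin{cor}
Let $\G$ be a compact matrix quantum group of Kac type such that $L^\infty(\G)$ is of type I. Then $K$ can be chosen to be a Lie group. The algebra $\Pol(\G)$ is Noetherian, and its Gelfand--Kirillov dimension is the integer $\dim K$.
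\end{cor}

\begin{proof}
Let $u$ be a self-conjugate generating corepresentation, and let $V_1=1,V_2,\dots,V_r$ represent the classes modulo $\cR$. Choose $U\in\cR$ such that every $u\otimes V_i$ embeds in $\bigoplus_jV_j\otimes U$. Then $u^{\otimes k}$ embeds in a multiple of $\bigoplus_jV_j\otimes U^{\otimes k}$. An irreducible object of $\cR$ can occur only in the summand with $j=1$. So $U$ generates $\cR\simeq\Rep K$, and $K$ is a Lie group.

If one factor in \eqref{eq_twist} is $L$-bi-invariant, the twisted product is the pointwise one. By Noether's theorem on invariants of finite groups, $\HH_1$ is therefore a finite module over the finitely generated commutative algebra $\Pol(K)^{L\times L}$, which has dimension $\dim K$. Hence so is $\HH$, on the right and, by applying $*$, on the left.
\end{proof}

Theorem \ref{thm_cat} also applies on the dual side. Moore \cite{moore} proved that a locally compact group whose irreducible representations have bounded dimensions is virtually abelian. Krajczok and So{\l}tan \cite{ks} proved that a compact quantum group whose irreducible corepresentations have bounded dimensions is of Kac type. Its quantum dimensions are then the usual ones, and in general they dominate the usual ones. This gives the following.

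\begin{cor}
The irreducible corepresentations of a compact quantum group have bounded dimensions if and only if its corepresentation category is Morita equivalent to an extension of a fusion category by a group.
\end{cor}

Two questions remain open. First, the proof of Proposition \ref{prop_sigma} is not effective. We do not know how to bound $\dim\F$, and hence the index and the order of $L$, in terms of $n$ alone. Such a bound would be of interest already for finite-dimensional Kac algebras. Second, our arguments use the trace property of the Haar state throughout. They say nothing about quantum groups of type I which are not of Kac type, where the $q$-deformations have to be taken into account.

\end{document}
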